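# Volumes of hyperbolic 3-manifolds with many cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adams proved in 1988 that a hyperbolic 3-manifold with $n$ cusps has volume at least $v_3n=(1.0149\ldots)\,n$. We raise this bound to $\frac{\pi v_3}{\sqrt3}\,n=(1.8409\ldots)\,n$ for every $n\ge 5$, by showing that the cusps have mutually disjoint neighborhoods of volume $\pi/2$ each. Both statements fail for $n=4$.

## 1. Introduction

In [1], Adams studied how small a hyperbolic 3-manifold with $n$ cusps can be. He proved that its volume is at least $v_3n$, where $v_3=1.0149\ldots$ is the volume of the regular ideal tetrahedron. This bound is attained by non-orientable manifolds when $n=1$ or $2$.

Let $V_n$ be the least volume of an orientable hyperbolic 3-manifold with $n$ cusps, and let $v_8=3.6638\ldots$ be the volume of the regular ideal octahedron. Cao and Meyerhoff [6] proved $V_1=2v_3$, Agol [2] proved $V_2=v_8$, and Yoshida [15] proved $V_4=2v_8$. Agol [2] conjectured that the minimally twisted chain links realize $V_n$ for $n\le 10$. For larger $n$, smaller examples were pointed out by Venzke. They are cyclic covers of the Whitehead link complement, of volume $(n-1)v_8$ (see [2, 10]). As far as we know, the coefficient $v_3$ in Adams' lower bound has not been improved.

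This paper has three aims:

(i) to show that two cusp groups of a hyperbolic 3-manifold generate either their free product or a subgroup of finite index (Proposition 3.3);

(ii) to show that, if there are at least five cusps, then they have mutually disjoint neighborhoods of volume $\pi/2$ each (Theorem 2.4);

(iii) to deduce the lower bound $\frac{\pi v_3}{\sqrt3}\,n$ for the volume (Theorem 2.1).

We do not determine $V_n$ or its exact growth rate, and we do not settle Agol's conjecture. Our bound reduces the ratio between the known upper and lower growth rates from about $3.61$ to less than $2$. For $n=5$ it is within ten percent of the conjectured value.

The closest earlier work is that of Agol [3], which treats a single cusp. He studied the group generated by one cusp group and one further element, and showed that it has finite index when the maximal cusp has volume less than $\pi$. Theorem 2.5 below is a counterpart for two cusp groups, which is what is needed to expand all the cusps at once.

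The result (i) is an analogue of the theorem of Jaco and Shalen [9, Theorem VI.4.1] on two-generator subgroups. The idea of obtaining geometric estimates from a paradoxical decomposition of the area measure on the sphere is due to Culler and Shalen [7] (see also [4]). We construct the decomposition by the fixed point argument of Furstenberg and Zimmer (see [16, Section 4.3]), so neither the tameness theorem nor the density theorem is needed.

Section 2 states the results. Section 3 treats subgroups generated by two cusp groups, and Section 4 proves an area inequality for free products of cusp groups. The proofs of the main results are completed in Section 5.

Manifolds are connected but need not be orientable. We write $G$ for the full isometry group of $\mathbb H^3$, and $S^2=\mathbb C\cup\{\infty\}$ for the sphere at infinity.

## 2. Main results

Let $M=\Gamma\backslash\mathbb H^3$ be a complete hyperbolic 3-manifold of finite volume, where $\Gamma$ is a torsion-free discrete subgroup of $G$. A *cusp point* is a point $\xi\in S^2$ fixed by a parabolic element of $\Gamma$. Its stabilizer $P_\xi$ in $\Gamma$ is called a *cusp group*. The cusps of $M$ correspond to the $\Gamma$-orbits of cusp points.

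The group $P_\xi$ preserves each horoball $B$ centered at $\xi$, and $P_\xi\backslash\partial B$ is a flat torus or a flat Klein bottle. In particular, $P_\xi$ is generated by two elements. Set
$$a(B)=\operatorname{area}(P_\xi\backslash\partial B).$$
This is defined whether or not $P_\xi\backslash B$ embeds in $M$. We have $\operatorname{vol}(P_\xi\backslash B)=a(B)/2$, and $a(gB)=a(B)$ for all $g\in\Gamma$.

Moving $\partial B$ a distance $s$ toward $\xi$ multiplies $a(B)$ by $e^{-2s}$. Hence each cusp point $\xi$ is the center of a unique horoball $B_\xi$ with
$$a(B_\xi)=\pi .$$

Our main result is the following.

**Theorem 2.1.** *Let $M$ be a complete hyperbolic 3-manifold of finite volume with $n\ge 5$ cusps. Then*
$$\operatorname{vol}(M)\ \ge\ \frac{\pi v_3}{\sqrt3}\,n=(1.8409\ldots)\,n .$$

Together with the covers of the Whitehead link complement, this gives the following estimate.

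**Corollary 2.2.** *For every $n\ge5$, we have*
$$\frac{v_8}{2}\,n\ <\ \frac{\pi v_3}{\sqrt3}\,n\ \le\ V_n\ \le\ v_8\,(n-1).$$

**Remark 2.3.** (1) The hypothesis $n\ge5$ cannot be weakened to $n\ge 4$, because
$$V_4=2v_8=7.327\ldots<7.363\ldots=4\cdot\frac{\pi v_3}{\sqrt3}.$$

(2) The complement of the minimally twisted 5-chain link has volume $10v_3$. Hence
$$9.204<V_5\le 10v_3=10.149\ldots .$$
By comparison, Adams' theorem gives $V_5>5.07$, and Yoshida's theorem together with Dehn filling gives $V_5>7.32$.

Theorem 2.1 is a consequence of the following statement about cusp neighborhoods.

**Theorem 2.4.** *Suppose that $M$ has at least five cusps, or that $\dim H_1(M;\mathbb Q)\ge5$. Then the horoballs $B_\xi$, where $\xi$ runs over all cusp points, have mutually disjoint interiors. Thus the cusps of $M$ have mutually disjoint embedded open neighborhoods of volume $\pi/2$ each.*

This in turn rests on the next theorem, which needs no hypothesis on the number of cusps.

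**Theorem 2.5.** *Let $\xi_1$ and $\xi_2$ be distinct cusp points, possibly in the same $\Gamma$-orbit. Let $B_1$ and $B_2$ be mutually tangent horoballs centered at $\xi_1$ and $\xi_2$. If*
$$a(B_1)\,a(B_2)<\pi^2,$$
*then $P_{\xi_1}$ and $P_{\xi_2}$ generate a subgroup of finite index in $\Gamma$.*

## 3. Subgroups generated by two cusp groups

In this section, $\xi_1$ and $\xi_2$ are distinct cusp points. We put
$$P_i=P_{\xi_i},\qquad H=\langle P_1,P_2\rangle,\qquad N=H\backslash\mathbb H^3,$$
and we assume that $H$ has infinite index in $\Gamma$. Then $N$ has infinite volume. The group $H$ is finitely generated. It is not virtually abelian, because it contains parabolic elements with different fixed points.

We begin with a standard fact.

**Lemma 3.1.** *The manifold $N$ has the homotopy type of a finite complex, and $\chi(N)\le-1$.*

*Proof.* By Scott's core theorem [12], there is a compact submanifold $C\subset N$ whose inclusion induces an isomorphism of fundamental groups. The manifold $N$ is irreducible and contains no two-sided projective plane. After adding 3-balls to $C$, we may assume that the same holds for $C$. Since $\pi_1(C)$ is infinite, $C$ is aspherical. Thus $C\to N$ is a homotopy equivalence.

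It remains to show that $\chi(C)<0$. By passing to the orientation double cover, we may assume that $N$ is orientable. No component of $\partial C$ is a sphere, and $\chi(\partial C)=2\chi(C)$.

Suppose that $\chi(C)\ge0$. Then every component $T$ of $\partial C$ is a torus. Since $C$ is irreducible and is not a solid torus, $T$ is incompressible in $C$, and hence in $N$. Thus $\pi_1(T)$ is a parabolic group of rank two. It follows that $T$ is parallel to a horospherical cross-section of a rank two cusp of $N$ (see [14]). So $T$ cuts off an end $T\times[0,\infty)$ of finite volume.

The core $C$ does not lie in this end, because $\pi_1(C)$ is not abelian. Hence $N$ is the union of $C$ and finitely many ends of finite volume. This contradicts the fact that $N$ has infinite volume. $\square$

Let $\varphi:P_1*P_2\to H$ be the epimorphism induced by the inclusions.

**Lemma 3.2.** *The homomorphism $\varphi$ induces an isomorphism on $H_1(\,\cdot\,;\mathbb F_2)$ and a surjection on $H_2(\,\cdot\,;\mathbb F_2)$.*

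*Proof.* Put $b_j=\dim H_j(N;\mathbb F_2)=\dim H_j(H;\mathbb F_2)$. Let $k=1$ if $\xi_1$ and $\xi_2$ lie in the same $H$-orbit, and let $k=2$ otherwise.

Since $P_i\subset H\subset\Gamma$, the group $P_i$ is the full stabilizer of $\xi_i$ in $H$. Hence sufficiently small horoballs centered at $\xi_1,\dots,\xi_k$ project to disjoint embedded cusp neighborhoods $E_1,\dots,E_k$ in $N$. Each $T_i=\partial E_i$ is a closed aspherical surface with fundamental group $P_i$.

Let $N_0$ be the closure of $N-\bigcup_i E_i$. It is connected, and it is noncompact because it has infinite volume. So, for each $i$, there is a proper line in $N$ which comes out of the cusp $E_i$, crosses $T_i$ once, and then stays in the interior of $N_0$. The mod 2 intersection numbers with these lines show that $[T_1],\dots,[T_k]$ are linearly independent in $H_2(N;\mathbb F_2)$. Thus $b_2\ge k$. Since $b_0=1$ and $b_3=0$, Lemma 3.1 gives
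$$b_1=1+b_2-\chi(N)\ \ge\ b_2+2\ \ge\ k+2. \tag{3.1}$$

On the other hand, $H_1(H;\mathbb F_2)$ is spanned by the images of the two-dimensional spaces $H_1(P_1;\mathbb F_2)$ and $H_1(P_2;\mathbb F_2)$. When $k=1$, the groups $P_1$ and $P_2$ are conjugate in $H$, so these images coincide. Hence
$$b_1\le 2k. \tag{3.2}$$

The inequalities (3.1) and (3.2) force $k=2$, $b_1=4$ and $b_2=2$. The map induced by $\varphi$ on $H_1$ is then a surjection between four-dimensional spaces, so it is an isomorphism. The classes $[T_1]$ and $[T_2]$ form a basis of $H_2(H;\mathbb F_2)$, and $[T_i]$ comes from $H_2(P_i;\mathbb F_2)$. Hence the map induced on $H_2$ is surjective. $\square$

**Proposition 3.3.** *If $H=\langle P_1,P_2\rangle$ has infinite index in $\Gamma$, then $\varphi:P_1*P_2\to H$ is an isomorphism.*

*Proof.* For a group $A$, define the mod 2 lower central series by $A_1=A$ and $A_{j+1}=[A,A_j]\,A_j^2$. Stallings' theorem [13] states the following. If a homomorphism $A\to A'$ induces an isomorphism on $H_1(\,\cdot\,;\mathbb F_2)$ and a surjection on $H_2(\,\cdot\,;\mathbb F_2)$, then it induces an isomorphism $A/A_j\to A'/A'_j$ for every $j$.

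By Lemma 3.2, it follows that $\ker\varphi\subset\bigcap_jA_j$, where $A=P_1*P_2$. So it suffices to show that $A$ is residually a finite 2-group.

Each $P_i$ is isomorphic to $\mathbb Z^2$ or to the Klein bottle group $\mathbb Z\rtimes\mathbb Z$. The quotients $(\mathbb Z/2^m)^2$ and $\mathbb Z/2^m\rtimes\mathbb Z/2^m$ show that these groups are residually finite 2-groups. By Gruenberg's theorem [8], a free product of residually finite 2-groups is again residually a finite 2-group. Hence $\ker\varphi$ is trivial. $\square$

## 4. An area inequality for free products of cusp groups

The following lemma supplies a measurable substitute for the two complementary regions in Klein's combination theorem. Null sets in $S^2$ are taken with respect to Lebesgue measure.

**Lemma 4.1.** *Let $H$ be a discrete subgroup of $G$ which is the free product of two subgroups $P_1$ and $P_2$. Then there is a measurable function $f:S^2\to[0,1]$ such that, for almost every $z$,*
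$$\sum_{g\in P_1}f(gz)\le1\qquad\text{and}\qquad\sum_{g\in P_2}\bigl(1-f(gz)\bigr)\le1 . \tag{4.1}$$

*Proof.* Give $G$ its Haar measure. Let $\mathcal K\subset L^\infty(G)$ be the set of real functions $F$ with $0\le F\le1$ such that, for almost every $x\in G$,
$$\sum_{g\in P_1}F(gx)\le1\qquad\text{and}\qquad\sum_{g\in P_2}\bigl(1-F(gx)\bigr)\le1 . \tag{4.2}$$

We first show that $\mathcal K$ is nonempty. Let $U\subset H$ consist of the identity and the elements whose reduced word begins with a nontrivial element of $P_2$. For each $w\in H$, there is exactly one $g\in P_1$ with $gw\in U$, and there is at most one $g\in P_2$ with $gw\notin U$.

Since $H$ is discrete, there is a Borel set $D\subset G$ which meets each coset $Hx$ in exactly one point. Define $c:G\to H$ by $c(hd)=h$ for $h\in H$ and $d\in D$. Then $c$ is a Borel map, and $c(hx)=h\,c(x)$ for all $h\in H$. So the characteristic function of $c^{-1}(U)$ belongs to $\mathcal K$.

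The conditions (4.2) are equivalent to the same inequalities for all finite partial sums. Each of these defines a convex weak\* closed subset of $L^\infty(G)$. Hence $\mathcal K$ is convex and weak\* compact. Right translations commute with left translations and preserve null sets. So $G$ acts on $\mathcal K$ by the weak\* continuous affine maps
$$(R_qF)(x)=F(xq)\qquad(q\in G).$$

Let $Q$ be the stabilizer of $\infty$ in $G$. It is the group $\mathbb C\rtimes(\mathbb R_{>0}\times O(2))$ of Euclidean similarities, which is solvable. The Markov–Kakutani theorem says that commuting continuous affine self-maps of a nonempty compact convex set have a common fixed point. Applying it successively along the derived series of $Q$, we obtain $F\in\mathcal K$ with $R_qF=F$ for all $q\in Q$.

The map $G\to S^2$, $x\mapsto x(\infty)$, is a smooth fiber bundle whose fibers are the cosets $xQ$. By Fubini's theorem, there is a measurable function $f:S^2\to[0,1]$ with $F(x)=f(x(\infty))$ for almost every $x$. A measurable subset of $S^2$ is null if and only if its preimage in $G$ is null. Hence (4.2) implies (4.1). $\square$

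**Proposition 4.2.** *Let $\xi_1$ and $\xi_2$ be distinct cusp points, and suppose that $P_1=P_{\xi_1}$ and $P_2=P_{\xi_2}$ generate their free product. If $B_1$ and $B_2$ are mutually tangent horoballs centered at $\xi_1$ and $\xi_2$, then*
$$a(B_1)\,a(B_2)\ge\pi^2 .$$

*Proof.* Put $a_i=a(B_i)$. We use the upper half-space model $\{(z,t):z\in\mathbb C,\ t>0\}$. After conjugation, we may assume that $\xi_1=\infty$, $\xi_2=0$, and the point of tangency is $(0,1)$. Then $B_1=\{t\ge1\}$. The inversion $\iota$ in the unit hemisphere interchanges $B_1$ and $B_2$, and it acts on $S^2$ by $\iota(z)=1/\bar z$. Let $f$ be the function given by Lemma 4.1, and let $dA$ be the Euclidean area element of $\mathbb C$.

The group $P_1$ acts freely on $\mathbb C$ by Euclidean isometries, with a fundamental domain $\Delta$ of area $a_1$. By the first inequality in (4.1),
$$\int_{\mathbb C}f\,dA=\int_\Delta\ \sum_{g\in P_1}f(gz)\,dA\ \le\ a_1 . \tag{4.3}$$

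Likewise, $\iota P_2\iota$ acts freely on $\mathbb C$ by Euclidean isometries, with a fundamental domain of area $a_2$. By the second inequality in (4.1), the same computation applies to the function $(1-f)\circ\iota$. Since $\iota$ multiplies area by $|z|^{-4}$ at $z$, we obtain
$$\int_{\mathbb C}\frac{1-f(z)}{|z|^4}\,dA=\int_{\mathbb C}(1-f)\circ\iota\ dA\ \le\ a_2 . \tag{4.4}$$

Let $r>0$. From (4.3), (4.4) and $0\le f\le1$, we have
$$
\begin{aligned}
\frac{a_1}{r^2}+r^2a_2
&\ \ge\ \int_{\mathbb C}\Bigl(f(z)\,\frac1{r^2}+\bigl(1-f(z)\bigr)\frac{r^2}{|z|^4}\Bigr)dA\\
&\ \ge\ \int_{\mathbb C}\min\Bigl\{\frac1{r^2},\frac{r^2}{|z|^4}\Bigr\}\,dA\\
&\ =\ \int_{|z|\le r}\frac{dA}{r^2}+\int_{|z|\ge r}\frac{r^2}{|z|^4}\,dA\ =\ 2\pi .
\end{aligned}
$$
Taking $r^2=\sqrt{a_1/a_2}$ gives $2\sqrt{a_1a_2}\ge2\pi$. $\square$

## 5. Proofs of Theorems 2.1, 2.4 and 2.5

*Proof of Theorem 2.5.* Suppose that $\langle P_{\xi_1},P_{\xi_2}\rangle$ has infinite index in $\Gamma$. By Proposition 3.3, it is the free product of $P_{\xi_1}$ and $P_{\xi_2}$. Proposition 4.2 then gives $a(B_1)\,a(B_2)\ge\pi^2$, contrary to the hypothesis. $\square$

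*Proof of Theorem 2.4.* We first check that no subgroup of finite index in $\Gamma$ is generated by four elements. Let $M'$ be a finite cover of $M$. It is the interior of a compact 3-manifold $X$ whose boundary has one torus or Klein bottle for each cusp of $M'$.

If $M$ has at least five cusps, then so does $M'$. By Poincaré–Lefschetz duality with $\mathbb F_2$ coefficients,
$$\dim H_1(X;\mathbb F_2)\ \ge\ \tfrac12\dim H_1(\partial X;\mathbb F_2)\ \ge\ 5 .$$
If instead $\dim H_1(M;\mathbb Q)\ge5$, then $\dim H_1(M';\mathbb Q)\ge5$ by the transfer. In either case, $\pi_1(M')$ needs at least five generators.

Now let $\xi_1$ and $\xi_2$ be distinct cusp points. The group $\langle P_{\xi_1},P_{\xi_2}\rangle$ is generated by four elements, so it has infinite index in $\Gamma$. Suppose that the interiors of $B_{\xi_1}$ and $B_{\xi_2}$ meet. Shrink $B_{\xi_2}$ to the horoball $B_2$ centered at $\xi_2$ which is tangent to $B_{\xi_1}$. Then $a(B_{\xi_1})\,a(B_2)<\pi^2$, which contradicts Theorem 2.5.

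Hence the horoballs $B_\xi$ have mutually disjoint interiors. Since $gB_\xi=B_{g\xi}$ for all $g\in\Gamma$, the quotients $P_\xi\backslash\operatorname{int}B_\xi$, one for each cusp, embed disjointly in $M$. Each of them has volume $a(B_\xi)/2=\pi/2$. $\square$

*Proof of Theorem 2.1.* We use Böröczky's bound for horoball packings [5], in the following form (see [11] and [1]). If $E$ is a union of mutually disjoint embedded horoball neighborhoods of the cusps of a finite-volume hyperbolic 3-manifold $M$, then
$$\operatorname{vol}(E)\ \le\ \frac{\sqrt3}{2v_3}\operatorname{vol}(M). \tag{5.1}$$
The non-orientable case follows from the orientable case by passing to the orientation double cover.

By Theorem 2.4, we may choose $E$ with $\operatorname{vol}(E)=n\pi/2$. Hence
$$\operatorname{vol}(M)\ \ge\ \frac{2v_3}{\sqrt3}\cdot\frac{n\pi}{2}=\frac{\pi v_3}{\sqrt3}\,n .\qquad\square$$

**Remark 5.1.** Theorem 2.4 leaves little room for improvement. The inequality (5.1), applied to the minimally twisted 5-chain link complement, shows that the volume $\pi/2=1.570\ldots$ cannot be replaced by any number greater than $\sqrt3=1.732\ldots$. By (5.1) and Remark 2.3(1), the conclusion of Theorem 2.4 fails for the four-cusped manifold of volume $2v_8$.

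## References

[1] C. Adams, *Volumes of $N$-cusped hyperbolic 3-manifolds*, J. London Math. Soc. (2) **38** (1988), 555–565.

[2] I. Agol, *The minimal volume orientable hyperbolic 2-cusped 3-manifolds*, Proc. Amer. Math. Soc. **138** (2010), 3723–3732.

[3] I. Agol, *Bounds on exceptional Dehn filling II*, Geom. Topol. **14** (2010), 1921–1940.

[4] J. Anderson, R. Canary, M. Culler and P. Shalen, *Free Kleinian groups and volumes of hyperbolic 3-manifolds*, J. Differential Geom. **43** (1996), 738–782.

[5] K. Böröczky, *Packing of spheres in spaces of constant curvature*, Acta Math. Acad. Sci. Hungar. **32** (1978), 243–261.

[6] C. Cao and G. R. Meyerhoff, *The orientable cusped hyperbolic 3-manifolds of minimum volume*, Invent. Math. **146** (2001), 451–478.

[7] M. Culler and P. Shalen, *Paradoxical decompositions, 2-generator Kleinian groups, and volumes of hyperbolic 3-manifolds*, J. Amer. Math. Soc. **5** (1992), 231–288.

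[8] K. W. Gruenberg, *Residual properties of infinite soluble groups*, Proc. London Math. Soc. (3) **7** (1957), 29–62.

[9] W. Jaco and P. Shalen, *Seifert fibered spaces in 3-manifolds*, Mem. Amer. Math. Soc. **21** (1979), no. 220.

[10] J. Kaiser, J. Purcell and C. Rollins, *Volumes of chain links*, J. Knot Theory Ramifications **21** (2012), 1250115.

[11] R. Meyerhoff, *Sphere-packing and volume in hyperbolic 3-space*, Comment. Math. Helv. **61** (1986), 271–278.

[12] G. P. Scott, *Compact submanifolds of 3-manifolds*, J. London Math. Soc. (2) **7** (1973), 246–250.

[13] J. Stallings, *Homology and central series of groups*, J. Algebra **2** (1965), 170–181.

[14] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. (2) **87** (1968), 56–88.

[15] K. Yoshida, *The minimal volume orientable hyperbolic 3-manifold with 4 cusps*, Pacific J. Math. **266** (2013), 457–476.

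[16] R. J. Zimmer, *Ergodic theory and semisimple groups*, Monographs in Mathematics **81**, Birkhäuser, 1984.
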